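\documentclass[12pt]{amsart}

\newcommand{\bR}{\mathbf{R}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\epsilon}
\newcommand{\indc}{\mathbf{1}}
\newcommand{\Div}{\operatorname{div}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Euler Limit of Boltzmann with Saturation]{The Compressible Euler Limit\\ of the Boltzmann Equation\\ with Saturated Collision Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The derivation of the full Euler system from large solutions of the Boltzmann equation is obstructed by the heat flux, which is cubic in the velocity and is not controlled by the relative entropy. We overcome this obstruction in space dimension 3 for hard spheres and hard cutoff potentials, when the collision rate per particle saturates above a density threshold $m$. This is the equation from which renormalized solutions are built in [DiPerna--Lions, Ann. of Math. \textbf{130} (1989), 321--366]. First, we show by compensated integrability that collisions send very few particles to the region of phase space where the distribution function is large. Next we prove that every global solution with finite energy and entropy stays close to a classical Euler flow, provided that the initial relative entropy is bounded by some positive power of the Knudsen number $\eps$ and that $\ln m=o(|\ln\eps|^2)$. No bound on the density, on the temperature or on higher moments is assumed. Finally, we obtain the acoustic limit for fluctuations of any size $o(1/\sqrt{\ln(m/\eps)})$. The unsaturated case $m=\infty$ is not covered.
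\end{abstract}

\keywords{Boltzmann equation; Compressible Euler equations; Fluid dynamic limit; Acoustic limit; Relative entropy method; Compensated integrability}

\subjclass{35Q20, 35Q31; (76P05, 82C40)}

\maketitle

\section{Introduction}

The Euler equations of gas dynamics were derived from smooth solutions of the Boltzmann equation by T. Nishida \cite{Nishida} for analytic data, and by R. Caflisch \cite{Caflisch} by means of a Hilbert expansion. The latter method was refined in \cite{GJJ}, and is used in the recent derivation of fluid equations from hard sphere dynamics \cite{DHM}. Limits containing shocks are treated in \cite{CKK,GasDyn}. In all these works, the kinetic solution is controlled in norms that are much stronger than the entropy.

A second line of research, proposed in \cite{BGL2}, starts from the global solutions of R. DiPerna and P.-L. Lions \cite{dPL} and uses only the physical a priori bounds. It has led to the incompressible Navier--Stokes equations \cite{GSR}. Combined with the relative entropy method \cite{Dafermos,Yau}, it has also led to the incompressible Euler equations \cite{BGP,LionsMas,LSR}. The acoustic system has been obtained in this way for fluctuations of size $O(\sqrt\eps)$, where $\eps$ is the Knudsen number \cite{BGLac,GL,JLM}, although the formal derivation requires only that this size tend to $0$.

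The compressible Euler limit has remained out of reach of these methods: see chapter 6 of \cite{LNLSR} and the survey \cite{Golse}. One reason is that renormalized solutions are not known to satisfy the local conservation laws. Another one persists even for smooth solutions, and for models where these laws hold. The time derivative of the relative entropy with respect to a local Maxwellian contains the product of the temperature gradient by a third order moment, whereas the relative entropy controls only moments of order two.

This difficulty with large velocities has usually been removed by hypothesis. S. Olla, S.R.S. Varadhan and H.-T. Yau \cite{OVY} modify the kinetic energy of their particle system so that velocities are bounded. The kinetic models in \cite{BV,CarrilloKoo} lead to barotropic equations, which have no heat flux. The recent theorem of N. Alves \cite{Alves} on the nonisothermal BGK model bears on smooth solutions that are assumed to satisfy bounds uniform in $\eps$.

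In the present paper, we derive the full Euler system in space dimension 3, with unbounded velocities and without any assumption on the solutions beyond the energy and entropy inequalities, from the Boltzmann equation whose collision integral is multiplied by a factor $\kappa(n)$ depending on the local density $n$. One admissible choice is the normalization $\kappa(n)=(1+n/m)^{-1}$ of \cite{dPL}. Another is $\kappa(n)=\min(1,m/n)$, which leaves the Boltzmann equation unchanged wherever $n\le m$. The threshold $m$ may be fixed, or may grow faster than any power of $1/\eps$. The saturation does not bound the density, and collisions at high density are as frequent, per particle, as at density $m$. We do not prove the Euler limit for renormalized solutions of the unsaturated equation.

Our starting point is borrowed from fluid mechanics. Following E. Feireisl and A. Novotn\'y \cite{FN} and J. B\v rezina and E. Feireisl \cite{BF}, we multiply the relative entropy density by the temperature of the Euler flow, which replaces the heat flux with the entropy flux. In \cite{BF}, the latter is handled by truncating the entropy, and the inequality satisfied by the truncated entropy is part of the definition of a solution. No such inequality is provided by the H Theorem. The new point is that it does hold for the kinetic equation, up to an error $O(\frac m\eps\lambda^{-a})$ with $a>0$, where $\lambda$ is the truncation level. We deduce this from D. Serre's compensated integrability \cite{Serre} and from the geometry of collisions. The truncation costs only a factor $\sqrt{\ln\lambda}$ in Gronwall's inequality, so that one can afford to take for $\lambda$ a large power of $m/\eps$.

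The paper is organized as follows. Section \ref{S-Sets} contains two estimates on sets of velocities. Section \ref{S-Boltz} introduces the equation and proves the truncated H Theorem, with the error bound stated in Proposition \ref{P-Up}. Our main result is the stability estimate of Theorem \ref{T-Stab}, whose proof fills section \ref{S-Euler}; the Euler limit is Corollary \ref{C-Euler}. Section \ref{S-Ac} applies the same estimate to the acoustic limit: see Theorem \ref{T-Ac}.

\section{Two Estimates on Sets of Velocities}\label{S-Sets}

We begin with two observations that do not involve the Knudsen number. The first one says that a distribution function cannot be large on a large set of velocities, except on a small set of times and positions. It rests on the following result.

\begin{Thm}[Serre {\cite[Theorem 2.3]{Serre}}]\label{T-Serre}
There exists $C>0$ such that each smooth, compactly supported field $S$ of nonnegative symmetric $4\times4$ matrices on $\bR^4$ satisfies
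$$
\int_{\bR^4}(\det S)^{1/3}\le C\|\operatorname{Div}S\|_{L^1(\bR^4)}^{4/3}\,,
$$
where $\operatorname{Div}$ is the row-wise divergence.
\end{Thm}

The application of this inequality to the tensor $\cA$ below is also due to Serre \cite{Serre}. We need its consequence on level sets. Here $\bT^3=\bR^3/\mathbf Z^3$, and $|E|$ is the Lebesgue measure of $E\subset\bR^3$.

\begin{Lem}\label{L-Level}
Let $F\equiv F(t,x,v)\ge0$ on $\bR_+\times\bT^3\times\bR^3$ satisfy the bound $\iint(1+|v|^2)Fdxdv\le N$ for a.e. $t$, and the local conservation laws
\begin{equation}\label{Cons}
\partial_t\int Fdv+\Div_x\int vFdv=0\,,\quad\partial_t\int vFdv+\Div_x\int v^{\otimes2}Fdv=0\,.
\end{equation}
For $s>0$, set $E_s(t,x):=\{v\,|\,F(t,x,v)>s\}$. Then, for each $T>0$,
$$
\int_0^T\!\!\int_{\bT^3}|E_s|dxdt\le\frac{TN}s\,,\qquad\int_0^T\!\!\int_{\bT^3}|E_s|^{4/3}dxdt\le C_T\left(\frac Ns\right)^{10/9}.
$$
\end{Lem}

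\begin{proof}
The first bound is Chebyshev's inequality. For the second one, consider
$$
\cA(t,x):=\int(1,v)^{\otimes2}Fdv\ge0\,,
$$
extended periodically in $x$. By (\ref{Cons}), $\operatorname{Div}_{t,x}\cA=0$. Let $\chi_1\ge0$ in $C_c^\infty(\bR^3)$ be equal to $1$ on $[0,1]^3$. For $0<\tau<T$, let $\chi_0\in C_c^\infty((0,T+1))$ satisfy $0\le\chi_0\le1$, $\chi_0=1$ on $[\tau,T]$ and $\|\chi_0'\|_{L^1}=2$. If $\cA_j$ is a mollification of $\cA$ at a small enough scale, then
$$
\|\operatorname{Div}(\chi_0\chi_1\cA_j)\|_{L^1}=\|\cA_j\nabla_{t,x}(\chi_0\chi_1)\|_{L^1}\le C(1+T)N\,.
$$
Apply Theorem \ref{T-Serre}, remove the mollification by Fatou's lemma, and let $\tau\to0$. This gives
\begin{equation}\label{Det}
\int_0^T\!\!\int_{\bT^3}(\det\cA)^{1/3}dxdt\le C_TN^{4/3}\,.
\end{equation}

Let $E\subset\bR^3$ have positive finite measure, finite second moment, and barycenter $\bar v$. Then
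$$
\det\int_E(1,v)^{\otimes2}dv=|E|\det\int_E(v-\bar v)^{\otimes2}dv\ge c|E|^6\,.
$$
Indeed, after a volume preserving affine map, $\bar v=0$ and the $3\times3$ matrix above is $\mu I$, with $3\mu=\int_E|v|^2dv\ge c|E|^{5/3}$. Since $F\ge s\indc_{E_s}$, it follows that $(\det\cA)^{1/3}\ge cs^{4/3}|E_s|^2$. By (\ref{Det}) and H\"older's inequality,
$$
\iint|E_s|^{4/3}\le\left(\iint|E_s|\right)^{2/3}\left(\iint|E_s|^2\right)^{1/3}\le C_T\left(\frac Ns\right)^{\frac23+\frac49}.\qedhere
$$
\end{proof}

The second observation says that few collisions connect two small sets of velocities. Let $d\sigma$ be the uniform probability measure on $\bS^2$, and set
\begin{equation}\label{Coll}
v':=\tfrac12(v+v_*)+\tfrac12|v-v_*|\sigma\,,\qquad v'_*:=\tfrac12(v+v_*)-\tfrac12|v-v_*|\sigma\,.
\end{equation}
The link between collisions and the Radon transform is classical \cite{Lions,Wennberg}. The bound on the Radon transform used below is an endpoint estimate of D. Oberlin and E. Stein \cite{OS}; we include its short proof.

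\begin{Lem}\label{L-Radon}
Let $0<\gamma\le1$. For all $S,E\subset\bR^3$ of finite measure and all $v_*\in\bR^3$,
$$
\iint_{\bR^3\times\bS^2}|v-v_*|^\gamma\indc_S(v)\indc_E(v')dvd\sigma\le C|S|^{1-\gamma}(|S||E|)^{2\gamma/3}\,.
$$
\end{Lem}

\begin{proof}
For $\gamma=0$ the integral is at most $|S|$. By H\"older's inequality, it is therefore enough to treat the case $\gamma=1$, and we may assume that $v_*=0$. Write $v'=(v\cdot e)e$ with $e\in\bS^2$ and $v\cdot e>0$. Then $|v|d\sigma=\frac1\pi(v\cdot e)de$, where $de$ is the area element, so that the integral is
$$
I=\frac1\pi\int_{\bS^2}\int_0^\infty r\indc_E(re)a(e,r)drde\,,
$$
where $a(e,r)$ is the area of $S\cap\{v\cdot e=r\}$.

One has $\int_\bR a(e,r)dr=|S|$. The Fourier transform of $a(e,\cdot)$ is $\xi\mapsto\widehat{\indc_S}(\xi e)$, so that Plancherel's theorem gives
$$
\int_{\bS^2}\int_\bR|\partial_ra|^2drde=C|S|\,.
$$
Since $\sup_ra^{3/2}\le\frac32\|a(e,\cdot)\|_{L^1}^{1/2}\|\partial_ra(e,\cdot)\|_{L^2}$, we find that
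$$
\int_{\bS^2}\sup_ra(e,r)^3de\le C|S|^2\,.
$$
Next, among the subsets of $\bR_+$ with given measure for $r^2dr$, the integral of $r$ is largest for an interval starting at $0$. Hence
$$
\int_0^\infty r\indc_E(re)dr\le C\left(\int_0^\infty r^2\indc_E(re)dr\right)^{2/3}.
$$
H\"older's inequality on $\bS^2$ with exponents $3$ and $\frac32$ yields $I\le C|S|^{2/3}|E|^{2/3}$.
\end{proof}

\section{The Boltzmann Equation with Saturated Collision Rate}\label{S-Boltz}

Consider the Cauchy problem, with $0<\eps\le1$,
\begin{equation}\label{Boltz}
\left\{
\begin{aligned}
&\partial_tF+v\cdot\nabla_xF=\frac1\eps\kappa(n)\cB(F,F)\,,\qquad(x,v)\in\bT^3\times\bR^3\,,\\
&F\big|_{t=0}=F^{in}\,,
\end{aligned}
\right.
\end{equation}
where $n(t,x):=\int Fdv$. The transport operator is denoted by $\cT:=\partial_t+v\cdot\nabla_x$.

\subsection{Formal structure of the equation}

With $F_*,F',F'_*$ standing for the values of $F$ at $v_*$ and at the velocities (\ref{Coll}), the collision integral is
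$$
\cB(F,F):=\iint_{\bR^3\times\bS^2}(F'F'_*-FF_*)b(v-v_*,\sigma)dv_*d\sigma\,.
$$
The kernel $b(z,\sigma)$ is a function of $|z|$ and $z\cdot\sigma$. We assume that, for some $0<\gamma\le1$ and $C_b\ge1$,
\begin{equation}\label{Hypb}
C_b^{-1}(1\wedge|z|)\le b(z,\sigma)\le C_b|z|^\gamma\,,
\end{equation}
where $\wedge$ denotes the minimum. This covers hard spheres, and hard cutoff potentials whose angular factor is bounded above and below. It also covers the truncated kernels $j\wedge b$, uniformly in $j\ge1$. The measure $d\beta:=b\,dvdv_*d\sigma$ is invariant under the exchange of the two particles, and under the exchange of the primed and unprimed velocities. For a function $\phi$ of $v$, we set $\Delta\phi:=\phi'+\phi'_*-\phi-\phi_*$.

The factor $\kappa$ is a Lipschitz function such that $n^2\kappa'(n)$ is bounded and, for some $m\ge1$,
\begin{equation}\label{Hypk}
\frac1{1+n/m}\le\kappa(n)\le1\wedge\frac mn\,.
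\end{equation}
The entropy production rate is
$$
\cD:=\frac{\kappa(n)}4\int(F'F'_*-FF_*)\ln\frac{F'F'_*}{FF_*}\,d\beta\ge0\,.
$$
The Maxwellians are denoted by
$$
\cM_{\rho,u,\theta}(v):=\frac{\rho}{(2\pi\theta)^{3/2}}e^{-|v-u|^2/2\theta}\,,
$$
and the relative entropy by
$$
H(F|G):=\iint h(F|G)dxdv\,,\qquad h(F|G):=F\ln\frac FG-F+G\,.
$$

\subsection{Entropy solutions and a priori estimates}

The initial data satisfy $F^{in}\ge0$ and $(1+|v|^2+|\ln F^{in}|)F^{in}\in L^1(\bT^3\times\bR^3)$.

\begin{Def}\label{D-Sol}
An entropy solution of (\ref{Boltz}) is a nonnegative function $F\in C(\bR_+;L^1(\bT^3\times\bR^3))$ that solves (\ref{Boltz}) in the sense of distributions and satisfies, for each $t\ge0$,
\begin{align}
\iint|v|^2F(t)dxdv&\le\iint|v|^2F^{in}dxdv\,,\label{Energy}\\
\iint F\ln F(t)dxdv+\frac1\eps\int_0^t\!\!\int\cD dxds&\le\iint F^{in}\ln F^{in}dxdv\,.\label{Entropy}
\end{align}
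\end{Def}

No renormalization is needed. Indeed $n\kappa(n)\le m$, so that
\begin{equation}\label{L1}
\kappa(n)\int(1+|v|+|v_*|)FF_*d\beta\le Cm\int(1+|v|^2)Fdv\,.
\end{equation}
Thus the gain and loss terms in (\ref{Boltz}) are integrable with the weight $1+|v|$. In particular, entropy solutions satisfy the local conservation laws (\ref{Cons}). We shall not use the local conservation of energy.

Entropy solutions exist for all such data, by the construction of DiPerna and Lions \cite{dPL,dPL2} (see also \cite[\S5.3]{CIP}). If $b$ is bounded, the right hand side of (\ref{Boltz}) is globally Lipschitz on the positive cone of $L^1$, and (\ref{Boltz}) is the approximate problem of that construction; its solution is unique. If $b$ is unbounded, one truncates $b$ and applies the compactness argument of \cite{dPL,dPL2} with $m$ kept fixed. The factor $\kappa(n)\le1$ does not affect the bounds in that argument, and it converges a.e. along the approximation because $n$ does, by velocity averaging. The limit is a renormalized solution, hence a distributional one by (\ref{L1}). The results below apply to every entropy solution, however constructed.

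\subsection{The truncated H Theorem}

Let $\Phi(z):=z\ln z-z$. For $\lambda\ge e$, set
$$
\ell(z):=\ln(z\wedge\lambda)\,,\qquad\psi(z):=\ln_+(z/\lambda)\,,
$$
and let $\Phi_\lambda$ and $\Psi_\lambda$ be the primitives of $\ell$ and $\psi$ that vanish at $0$. Both are convex, and
\begin{equation}\label{Phil}
\Phi=\Phi_\lambda+\Psi_\lambda\,,\qquad\Psi_\lambda\ge0\,,\qquad|\Phi_\lambda(z)|\le z(1+|\ell(z)|)\,.
\end{equation}
The error due to the truncation is measured by
$$
\cU_\lambda(t,x):=\kappa(n)\int FF_*\big(\psi(F')-\psi(F)\big)_+d\beta\,.
$$
This quantity involves only the collisions that send a particle to a velocity where $F$ is larger than before, and larger than $\lambda$.

\begin{Prop}\label{P-Up}
Let $F$ be an entropy solution of (\ref{Boltz}), and let $N:=\iint(1+|v|^2)F^{in}dxdv$. Then
$$
\int_0^T\!\!\int_{\bT^3}\cU_\lambda dxdt\le CmN^{1+\gamma/9}\lambda^{-\gamma/9}\,,
$$
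where $C$ depends only on $T$, $C_b$ and $\gamma$.
\end{Prop}

\begin{proof}
With the notation of Lemma \ref{L-Level},
$$
F\big(\psi(F')-\psi(F)\big)_+=\int_\lambda^\infty F\indc_{F\le\mu<F'}\frac{d\mu}\mu\le\int_\lambda^\infty\!\!\int_0^\mu\indc_{E_s}(v)\indc_{E_\mu}(v')ds\frac{d\mu}\mu\,.
$$
Integrate first in $(v,\sigma)$ with $v_*$ fixed, using (\ref{Hypb}) and Lemma \ref{L-Radon}. The resulting bound does not depend on $v_*$, and $\kappa(n)\int F_*dv_*\le m$. Hence
$$
\cU_\lambda\le Cm\int_\lambda^\infty\!\!\int_0^\mu|E_s|^{1-\gamma}|E_s|^{2\gamma/3}|E_\mu|^{2\gamma/3}ds\frac{d\mu}\mu\,.
$$
Now integrate in $(t,x)$, and apply H\"older's inequality with exponents $\frac1{1-\gamma},\frac2\gamma,\frac2\gamma$ together with Lemma \ref{L-Level}. We find
$$
\int_0^T\!\!\int\cU_\lambda dxdt\le CmN^{1+\gamma/9}\int_\lambda^\infty\!\!\int_0^\mu s^{-1+4\gamma/9}\mu^{-5\gamma/9}ds\frac{d\mu}\mu\,,
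$$
and the last double integral is equal to $C\lambda^{-\gamma/9}$.
\end{proof}

\begin{Lem}\label{L-TruncH}
Let $F$ be an entropy solution of (\ref{Boltz}), and let $\varphi\ge0$ belong to $C^1([0,T]\times\bT^3)$. For each $t\in[0,T]$,
\begin{equation}\label{TruncH}
\left[\iint\varphi\Phi_\lambda(F)dxdv\right]_0^t\ge\int_0^t\!\!\iint\Phi_\lambda(F)\cT\varphi\,dxdvds-\frac1\eps\int_0^t\!\!\int\varphi(\cD+\cU_\lambda)dxds\,.
\end{equation}
\end{Lem}

\begin{proof}
Distinguishing the cases $F\ge e^{-|v|}$ and $F<e^{-|v|}$, one sees that
\begin{equation}\label{Lnminus}
F\ln_-F\le|v|F+Ce^{-|v|/2}\,.
\end{equation}
Hence $(1+|v|)\Phi_\lambda(F)$ is bounded in $L^1(dxdv)$, and $\kappa(n)\int FF_*\ln_-F\,d\beta$ is bounded in $L^1(dx)$, uniformly in time.

For $0<\eta<1$, let $\ell_\eta:=\max(\ell,\ln\eta)$, and let $\Gamma_\eta$ be its primitive vanishing at $0$. Since $\ell_\eta$ is continuous and bounded while $\cT F$ is integrable, the chain rule along characteristics gives $\cT\Gamma_\eta(F)=\ell_\eta(F)\cT F$. Therefore
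$$
\left[\iint\varphi\Gamma_\eta(F)dxdv\right]_0^t=\int_0^t\!\!\iint\Gamma_\eta(F)\cT\varphi\,dxdvds+\frac1\eps\int_0^t\!\!\int\varphi I_\eta\,dxds\,,
$$
where
$$
I_\eta:=\kappa(n)\int FF_*\big(\ell_\eta(F')-\ell_\eta(F)\big)d\beta\,.
$$
As $\ell_\eta\ge\ell$, one has
$$
I_\eta\ge I-\kappa(n)\int FF_*\ln_+(\eta/F)d\beta\,,\qquad I:=\kappa(n)\int FF_*\big(\ell(F')-\ell(F)\big)d\beta\,,
$$
and the integrand in $I$ has an integrable positive part. By dominated convergence, the term containing $\ln_+(\eta/F)$ tends to $0$ in $L^1(dxds)$ as $\eta\to0$. Likewise $\Gamma_\eta(F)$ can be replaced with $\Phi_\lambda(F)$ in the limit, since $\Phi_\lambda(z)\le\Gamma_\eta(z)\le z\ln\lambda$.

It remains to check that $I\ge-\cD-\cU_\lambda$ at a.e. point $(t,x)$. At such a point $\cD$ and $\int FF_*d\beta$ are finite, and the symmetries of $d\beta$ give
$$
\cD=\frac{\kappa(n)}2\int h(FF_*|F'F'_*)d\beta=\frac{\kappa(n)}2\int FF_*\ln\frac{FF_*}{F'F'_*}d\beta\,.
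$$
Since $\ell=\ln-\psi$, exchanging the two particles shows that
$$
I=\frac{\kappa(n)}2\int FF_*\Delta\ell(F)d\beta=-\cD-\frac{\kappa(n)}2\int FF_*\Delta\psi(F)d\beta\,.
$$
Finally $\Delta\psi(F)\le(\psi(F')-\psi(F))_++(\psi(F'_*)-\psi(F_*))_+$, and each of these two terms contributes $\frac12\cU_\lambda$.
\end{proof}

\section{From the Boltzmann Equation with Saturated Collision Rate to the Compressible Euler Equations}\label{S-Euler}

\subsection{The Euler limit}

Let $(\rho,u,\theta)\in C^1([0,T]\times\bT^3)$ be a solution of the Euler equations for a monatomic gas,
\begin{equation}\label{Euler}
\left\{
\begin{aligned}
&\partial_t\rho+\Div_x(\rho u)=0\,,\\
&\rho(\partial_t+u\cdot\nabla_x)u+\nabla_x(\rho\theta)=0\,,\\
&(\partial_t+u\cdot\nabla_x)\theta+\tfrac23\theta\Div_xu=0\,,
\end{aligned}
\right.
\end{equation}
with $\rho,\theta>0$. Pick $R\ge1$ and $\omega\in(0,R]$ such that
\begin{equation}\label{HypE}
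R^{-1}\le\rho,\theta\le R\,,\qquad|u|\le R\,,\qquad|\nabla_xu|+|\nabla_x\theta|\le\omega\,,
\end{equation}
and set $\cM:=\cM_{\rho,u,\theta}$. In this section, $C$ and $c$ denote positive constants that depend only on $T$, $R$, $C_b$ and $\gamma$.

\begin{Thm}\label{T-Stab}
Assume (\ref{Hypb}), (\ref{Hypk}) and (\ref{HypE}). For all $\eps\in(0,1]$ and $m\ge1$, each entropy solution $F$ of (\ref{Boltz}) such that $H(F^{in}|\cM(0))\le1$ satisfies
\begin{equation}\label{Stab}
\begin{aligned}
\sup_{0\le t\le T}H(F|\cM)(t)&+\frac1\eps\int_0^T\!\!\int_{\bT^3}\cD dxdt\\
&\le Ce^{C\omega\sqrt{\ln(m/\eps)}}\big(H(F^{in}|\cM(0))+\omega^2\eps\big)\,.
\end{aligned}
\end{equation}
\end{Thm}

Set $V:=(v-u)/\sqrt\theta$. We recall Young's inequality
$$
(F-\cM)y\le h(F|\cM)+\cM(e^y-1-y)\,,\qquad y\in\bR\,.
$$
Take $y=\frac\eta4(1+|V|^2)\operatorname{sign}(F-\cM)$ with $0<\eta\le1$, so that $e^y-1-y\le\eta^2e^{(1+|V|^2)/4}$. Optimizing in $\eta$ gives
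\begin{equation}\label{CK}
\iint(1+|v|^2)|F-\cM|dxdv\le C\big(H(F|\cM)^{1/2}+H(F|\cM)\big)\,.
\end{equation}
Thus Theorem \ref{T-Stab} has the following immediate consequence.

\begin{Cor}\label{C-Euler}
Let $F_\eps$ be entropy solutions of (\ref{Boltz}) with thresholds $m_\eps\ge1$. Assume that, for some $\alpha\in(0,1]$,
$$
H(F^{in}_\eps|\cM(0))=O(\eps^\alpha)\quad\hbox{and}\quad\ln m_\eps=o(|\ln\eps|^2)\quad\hbox{as }\eps\to0\,.
$$
Then
$$
\sup_{0\le t\le T}H(F_\eps|\cM)(t)\le\eps^{\alpha-o(1)}\,.
$$
The densities of mass, momentum and energy of $F_\eps$ converge to those of the Euler flow in $L^\infty(0,T;L^1(\bT^3))$, at the rate $\eps^{\alpha/2-o(1)}$.
\end{Cor}

The Euler flow has arbitrary amplitude, and $T$ is any time before its first singularity. The data $F_\eps^{in}$ may be unbounded, may vanish on open sets, and need not have any finite moment of order larger than $2$.

The rest of this section is devoted to the proof of Theorem \ref{T-Stab}.

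\subsection{The relative entropy inequality}

Let $\lambda\ge\lambda_0:=\max(e,R^{5/2})$, so that $\cM\le\lambda$, and set $L:=\ln\lambda\ge1$. We write $h$ for $h(F|\cM)$, and define
$$
h_\lambda:=h-\Psi_\lambda(F)=\Phi_\lambda(F)-\Phi_\lambda(\cM)-\Phi_\lambda'(\cM)(F-\cM)\,.
$$
By convexity, $0\le h_\lambda\le h$. With $\Theta:=\max_{[0,T]\times\bT^3}\theta$, consider the functional
$$
\cE(t):=\iint\big(\theta h_\lambda+\Theta\Psi_\lambda(F)\big)dxdv\,.
$$
It is equivalent to the relative entropy, uniformly in $\lambda$:
\begin{equation}\label{Equiv}
R^{-1}H(F|\cM)\le\cE\le RH(F|\cM)\,.
\end{equation}
The two weights have different purposes. The weight $\theta$ makes the coefficient of $|v|^2F$ constant, so that no energy flux appears. The constant weight $\Theta$ ensures that the flux of $\Psi_\lambda(F)$ does not appear either.

\begin{Prop}\label{P-RelEnt}
For each $t\in[0,T]$,
\begin{equation}\label{RelEnt}
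\cE(t)+\frac1\eps\int_0^t\!\!\int\theta\cD dxds\le\cE(0)+\int_0^t\!\!\iint Jdvdxds+\frac1\eps\int_0^t\!\!\int(\Theta-\theta)\cU_\lambda dxds\,,
\end{equation}
where
$$
J:=h_\lambda\cT\theta-\theta(F-\cM)\cT\ln\cM\,.
$$
\end{Prop}

\begin{proof}
One has $-\theta\ln\cM=\frac12|v|^2+p$, where
$$
p:=\tfrac12|u|^2-u\cdot v-\theta\ln\frac{\rho}{(2\pi\theta)^{3/2}}
$$
is affine in $v$, with $C^1$ coefficients. Hence
$$
\cE=\iint\Big(\Theta\Phi(F)-(\Theta-\theta)\Phi_\lambda(F)+\tfrac12|v|^2F+pF+\theta\cM\Big)dxdv\,.
$$
We bound the increments of these five terms between $0$ and $t$; all the integrals below include the integration in time.
\begin{itemize}
\item By (\ref{Entropy}) and the conservation of mass, the first is at most $-\frac\Theta\eps\iint\cD$.
\item By Lemma \ref{L-TruncH} with $\varphi=\Theta-\theta$, the second is at most
$$
\iiint\Phi_\lambda(F)\cT\theta+\frac1\eps\iint(\Theta-\theta)(\cD+\cU_\lambda)\,.
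$$
\item By (\ref{Energy}), the third is nonpositive.
\item By (\ref{Cons}), the fourth is $\iiint F\cT p=-\iiint F\cT(\theta\ln\cM)$.
\item The fifth is $\iiint\cT(\theta\cM)$.
\end{itemize}
Adding these contributions gives (\ref{RelEnt}), because
$$
\Phi_\lambda(F)\cT\theta-F\cT(\theta\ln\cM)+\cT(\theta\cM)=J\,.
$$
Each of the three terms on the left hand side is integrable, so that $J$ is integrable.
\end{proof}

The Euler equations enter through the identities
\begin{equation}\label{TM}
\begin{aligned}
\cT\ln\cM&=A(V):\nabla_xu+\theta^{-1/2}B(V)\cdot\nabla_x\theta\,,\\
\cT\theta&=\theta^{1/2}V\cdot\nabla_x\theta-\tfrac23\theta\Div_xu\,,
\end{aligned}
\end{equation}
where $A(V):=V^{\otimes2}-\frac13|V|^2I$ and $B(V):=\frac12V(|V|^2-5)$.

\subsection{Control of the nonequilibrium part}

In this subsection and in the next one, we fix a point $(t,x)$ where $\cD$ and
$$
\bar h:=\int h\,dv
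$$
are finite; this holds a.e. We denote by $\|\cdot\|$ the norm of $L^2(\cM dv)$, and by $\Pi$ the orthogonal projection on the span of $1,v_1,v_2,v_3,|v|^2$ in that space. As in \cite{GSR}, we work with a square root fluctuation:
$$
g:=\sqrt{F/\cM}-1\,,\qquad g^\perp:=g-\Pi g\,.
$$
An elementary study of the function $z\ln z-z+1$ shows that
\begin{equation}\label{hg}
\cM g^2\le h\le C\cM g^2\big(1+\ln_+(F/\cM)\big)\,.
\end{equation}

\begin{Lem}\label{L-Relax}
One has $\|g\|^2\le\bar h$ and $\|g^\perp\|\le C(\sqrt\cD+\bar h)$.
\end{Lem}

\begin{proof}
The first bound follows from (\ref{hg}), and it implies the second one if $\bar h\ge1$. Assume that $\bar h\le1$. Then $\sqrt n\le\sqrt\rho+\|g\|\le C$, so that $\kappa(n)\ge c$ by (\ref{Hypk}). Set
$$
d\beta_0:=(1\wedge|v-v_*|)\cM\cM_*dvdv_*d\sigma\,.
$$
The spectral gap of the linearized collision operator \cite[Theorem 1.1]{BM} gives, after translating and rescaling the velocity,
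$$
\int(\Delta\phi)^2d\beta_0\ge c\|\phi-\Pi\phi\|^2\quad\hbox{for all }\phi\in L^2(\cM dv)\,.
$$
Since $\cM'\cM'_*=\cM\cM_*$, one has
$$
\sqrt{F'F'_*}-\sqrt{FF_*}=\sqrt{\cM\cM_*}\,(\Delta g+g'g'_*-gg_*)\,.
$$
The inequality $(y-z)\ln(y/z)\ge4(\sqrt y-\sqrt z)^2$ and (\ref{Hypb}) therefore imply that
$$
\int(\Delta g+g'g'_*-gg_*)^2d\beta_0\le C\cD\,.
$$
Finally $\int(g'g'_*)^2d\beta_0=\int(gg_*)^2d\beta_0\le\|g\|^4\le\bar h^2$, and the conclusion follows from the triangle inequality.
\end{proof}

\subsection{Control of the flux}

The next lemma takes the place of the assumption on large velocities that is usually made in the relative entropy method.

\begin{Lem}\label{L-Flux}
For a.e. $(t,x)\in[0,T]\times\bT^3$,
$$
\left|\int Jdv\right|\le C\omega\big(\sqrt L\,\bar h+\sqrt\cD+\lambda^{-1/4}\big)\,.
$$
\end{Lem}

\begin{proof}
Since $F-\cM=\cM(2g+g^2)$, we can write
$$
J=-2\theta\cM g\,\cT\ln\cM+K\,,\qquad K:=h_\lambda\cT\theta-\theta\cM g^2\cT\ln\cM\,.
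$$
The components of $A(V)$ and $B(V)$ are orthogonal to the range of $\Pi$. By (\ref{TM}), the integral of the first term in $J$ is thus bounded by $C\omega\|g^\perp\|$, which is estimated in Lemma \ref{L-Relax}. To estimate $K$, we split $\bR^3$ into
$$
\cG:=\{v\,|\,F\le\cM e^{2+|V|^2/8}\}
$$
and its complement.

\smallskip
\noindent
\textit{Contribution of $\cG$.} On $\cG$, one has $|g|\le Ce^{|V|^2/16}$, and (\ref{TM})--(\ref{hg}) give
$$
|K|\le C\omega(1+|V|^3)\cM g^2\,.
$$
At each velocity, either $|g|\le2|\Pi g|$ or $|g|\le2|g^\perp|$. Hence
$$
g^2\indc_\cG\le4|\Pi g|^2+Ce^{|V|^2/16}|g^\perp|\,.
$$
Now $|\Pi g|\le C(1+|V|^2)\|g\|$, and $(1+|V|^3)e^{|V|^2/16}$ belongs to $L^2(\cM dv)$. Therefore
$$
\int_\cG|K|dv\le C\omega(\|g\|^2+\|g^\perp\|)\le C\omega(\bar h+\sqrt\cD)\,.
$$

\smallskip
\noindent
\textit{Contribution of the complement of $\cG$.} On this set $\ln(F/\cM)\ge2+\frac18|V|^2$, and $h\ge F(\ln(F/\cM)-1)$. Consequently
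\begin{equation}\label{Big}
F(1+|V|^2+\ln_+F)\le Ch\,,\qquad\cM g^2\le F\,,\qquad0\le\cM g\le Fe^{-|V|^2/16}\,.
\end{equation}
By (\ref{TM}),
$$
K=-\tfrac23\theta h_\lambda\Div_xu-\theta\cM g^2A(V):\nabla_xu+\theta^{1/2}\nabla_x\theta\cdot\big(W+2\cM gB(V)\big)\,,
$$
where $W:=Vh_\lambda-(F-\cM)B(V)$. In view of (\ref{Big}), all the terms except the one containing $W$ are bounded by $C\omega h$.

The cubic terms in $W$ cancel. Indeed, writing $\ln\cM=l-\frac12|V|^2$, where $l$ is independent of $v$ and $|l|\le C$, one finds that
$$
W=V\Big(\Phi_\lambda(F)-\Phi(\cM)-(l-\tfrac52)(F-\cM)\Big)\,.
$$
Since $\cM\le Fe^{-|V|^2/8}$, one has $|\Phi(\cM)|\le CF$. Thus (\ref{Phil}) and (\ref{Big}) give
$$
|W|\le Ch+|V|F|\ell(F)|\,.
$$
We bound the last term in four cases.
\begin{itemize}
\item If $F\ge1$, then $\ell(F)\le\sqrt L\sqrt{\ln F}$, so that
$$
|V|F|\ell(F)|\le\sqrt L\,F(|V|^2+\ln F)\le C\sqrt L\,h\,.
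$$
\item If $F<1$ and $|V|\le\sqrt L$, then $|\ell(F)|\le|\ln\cM|\le C(1+|V|^2)$, and the same bound $C\sqrt L\,h$ follows.
\item If $e^{-\sqrt L|V|}\le F<1$, then $|V|F|\ell(F)|\le\sqrt L|V|^2F\le C\sqrt L\,h$.
\item If $|V|>\sqrt L$ and $F<e^{-\sqrt L|V|}$, then
$$
|V|F|\ell(F)|\le C|V|\sqrt F\le Ce^{-L/4}|V|e^{-|V|/4}\,,
$$
and the integral of the right hand side is at most $C\lambda^{-1/4}$.
\end{itemize}
Altogether,
$$
\int_{\bR^3\setminus\cG}|K|dv\le C\omega(\sqrt L\,\bar h+\lambda^{-1/4})\,,
$$
which completes the proof.
\end{proof}

\subsection{Convergence to the compressible Euler equations}

We now collect these estimates. By (\ref{CK}), the assumption $H(F^{in}|\cM(0))\le1$ implies that $N\le C$ in Proposition \ref{P-Up}. By (\ref{Euler})--(\ref{HypE}), one has $|\partial_t\theta|+|\nabla_x\theta|\le C\omega$, and hence $\Theta-\theta\le C\omega$. Moreover
$$
C\omega\sqrt\cD\le\frac{\theta\cD}{2\eps}+C'\omega^2\eps\,.
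$$
Insert Lemma \ref{L-Flux} and Proposition \ref{P-Up} in (\ref{RelEnt}). Using (\ref{Equiv}) and the inequality $\lambda^{-1/4}\le\frac m\eps\lambda^{-\gamma/9}$, we arrive at
$$
\cE(t)+\frac1{2\eps}\int_0^t\!\!\int\theta\cD dxds\le\cE(0)+C\omega\sqrt L\int_0^t\cE(s)ds+C\omega^2\eps+C\omega\frac m\eps\lambda^{-\gamma/9}\,.
$$
Choose
$$
\lambda:=\lambda_0\left(\frac{Rm}{\omega\eps^2}\right)^{9/\gamma}\ge\lambda_0\,.
$$
The last term above is then at most $C\omega^2\eps$, while
$$
\omega\sqrt L\le C\omega\Big(1+\sqrt{\ln(R/\omega)}+\sqrt{\ln(m/\eps)}\Big)\le C+C\omega\sqrt{\ln(m/\eps)}\,.
$$
The function $\cE$ is bounded on $[0,T]$, by (\ref{Energy})--(\ref{Entropy}) and (\ref{Equiv}). Gronwall's inequality and (\ref{Equiv}) yield (\ref{Stab}), and Theorem \ref{T-Stab} is proved.

\section{From the Boltzmann Equation with Saturated Collision Rate to the Acoustic System}\label{S-Ac}

The exponent in (\ref{Stab}) is proportional to $\omega$. For flows of small amplitude, the amplification factor is therefore bounded, and no rate of convergence is needed at the initial time.

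Let $M:=\cM_{1,0,1}$, and let $\|\cdot\|_2$ be the norm of $L^2(Mdxdv)$. Given $(\varrho^{in},w^{in},\vartheta^{in})\in L^2(\bT^3)$, let $(\varrho,w,\vartheta)$ be the corresponding solution of the acoustic system
\begin{equation}\label{Ac}
\partial_t\varrho+\Div_xw=0\,,\quad\partial_tw+\nabla_x(\varrho+\vartheta)=0\,,\quad\partial_t\vartheta+\tfrac23\Div_xw=0\,,
\end{equation}
and set
\begin{equation}\label{Inf}
f:=\varrho+w\cdot v+\tfrac12\vartheta(|v|^2-3)\,.
\end{equation}
The quantity $\|f(t)\|_2^2=\int(\varrho^2+|w|^2+\frac32\vartheta^2)dx$ is independent of $t$. Our assumption on the data is the entropic convergence introduced in \cite{BGL2}.

\begin{Thm}\label{T-Ac}
Let $\delta_\eps>0$ and $m_\eps\ge1$ satisfy
\begin{equation}\label{Scal}
\delta_\eps\sqrt{\ln(m_\eps/\eps)}\to0\quad\hbox{as }\eps\to0\,.
\end{equation}
Let $F_\eps=M(1+\delta_\eps f_\eps)$ be entropy solutions of (\ref{Boltz}) with thresholds $m_\eps$. Assume that $f_\eps(0)\to f(0)$ weakly in $L^1((1+|v|^2)Mdxdv)$, and that
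$$
\delta_\eps^{-2}H(F_\eps^{in}|M)\to\tfrac12\|f(0)\|_2^2\,.
$$
Then, for each $T>0$,
$$
\sup_{0\le t\le T}\iint(1+|v|^2)|f_\eps-f|Mdxdv\to0\quad\hbox{as }\eps\to0\,.
$$
\end{Thm}

\begin{proof}
Write $\delta=\delta_\eps$, which tends to $0$ by (\ref{Scal}). Let $U^k$ be solutions of (\ref{Ac}) whose initial data are trigonometric polynomials converging in $L^2$ to $(\varrho^{in},w^{in},\vartheta^{in})$. Let $f^k$ be associated with $U^k$ by (\ref{Inf}). By linearity, $\eta_k:=\|f^k(t)-f(t)\|_2$ is independent of $t$, and $\eta_k\to0$.

Fix $k$. By the energy estimates for symmetric hyperbolic systems \cite[chapter 2]{Majda}, if $\delta$ is small enough, the solution of (\ref{Euler}) with data $(1,0,1)+\delta U^k(0)$ exists on $[0,T]$. It is equal to $(1,0,1)+\delta U^k+O(\delta^2)$ in $C([0,T];C^1(\bT^3))$. It therefore satisfies (\ref{HypE}) with $R=2$ and $\omega=C_k\delta$, for $\delta$ small enough. Its Maxwellian $\cM^k$ satisfies
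$$
\ln(\cM^k/M)=\delta f^k+O(\delta^2)(1+|v|^2)\,.
$$
In the identity
$$
\begin{aligned}
H(F_\eps|\cM^k)=H(F_\eps|M)&-\delta\iint Mf_\eps\ln\frac{\cM^k}Mdxdv\\
&+\iint\left(\cM^k-M-M\ln\frac{\cM^k}M\right)dxdv\,,
\end{aligned}
$$
set $t=0$, divide by $\delta^2$, and let $\eps\to0$. The assumptions on the data and dominated convergence give
$$
\delta^{-2}H(F^{in}_\eps|\cM^k(0))\to\tfrac12\|f(0)-f^k(0)\|_2^2=\tfrac12\eta_k^2\,.
$$
By (\ref{Scal}), the exponential in (\ref{Stab}) tends to $1$. Hence
$$
\limsup_{\eps\to0}\,\delta^{-2}\sup_{0\le t\le T}H(F_\eps|\cM^k)(t)\le C\eta_k^2\,,
$$
with $C$ independent of $k$. On the other hand, $\cM^k=M(1+\delta f^k)+O(\delta^2)$ in $L^1((1+|v|^2)dxdv)$, uniformly on $[0,T]$. With (\ref{CK}) and the Cauchy--Schwarz inequality, this gives
$$
\limsup_{\eps\to0}\sup_{0\le t\le T}\iint(1+|v|^2)|f_\eps-f|Mdxdv\le C\eta_k\,.
$$
It remains to let $k\to\infty$.
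\end{proof}

In particular, Theorem \ref{T-Ac} applies to $\delta_\eps=\eps^a$ for every $a>0$, with thresholds as large as $m_\eps=\exp(\eps^{-a})$. For renormalized solutions of the unsaturated equation, the result of \cite{JLM} requires $a\ge\frac12$.

\section{Conclusion and final remarks}

We have shown that, for the equation (\ref{Boltz}), the relative entropy method leads to the full Euler system without any control on large velocities. We add three comments on the proof.

\begin{itemize}
\item The upper bound $n\kappa(n)\le m$ is used in two ways. It makes the collision terms integrable, and it is applied to the collision partner in Proposition \ref{P-Up}. Without saturation, the bound on $\cU_\lambda$ would contain an additional factor $n(t,x)$, which Lemma \ref{L-Level} cannot absorb.

\item The assumption $\gamma>0$ provides the decay in Proposition \ref{P-Up}. The factor $|v-v_*|^\gamma$ slows down the collisions inside cold concentrations of particles, which compensated integrability does not exclude. Our argument gives nothing for Maxwell molecules.

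\item The factor $\sqrt L$ in Lemma \ref{L-Flux} comes from particles with speed of order $\sqrt L$, located where $\ln F$ is of order $L$. Each of them contributes $L$ to the relative entropy and $L^{3/2}$ to its flux. This is the origin of the two restrictions in Corollary \ref{C-Euler}.
\end{itemize}

Two questions are thus left open. One is to replace the rate $O(\eps^\alpha)$ in Corollary \ref{C-Euler} with an arbitrary $o(1)$. The other is to let $m\to\infty$ before $\eps\to0$, which is the compressible Euler limit for the renormalized solutions of \cite{dPL}. The proof above suggests the same approach to both: to bound the error in the truncated H Theorem by a small fraction of the entropy production, at a level $\lambda$ that is independent of $\eps$ and $m$.

\end{document}
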